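\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.7cm,right=2.7cm,top=2.4cm,bottom=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\fpl}{(-\Delta)_p^s\,}
\newcommand{\dS}{\,d\mathcal H^{N-1}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{A Fatou theorem for the fractional $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study solutions of the fractional $p$-Laplace equation in a bounded $C^{1,1}$ domain which vanish outside the domain and may blow up at its boundary at the natural rate $d^{-\gamma}$, where $d$ is the distance from the boundary. For all $s\in(0,1)$ and $p>1$ we prove that $d^\gamma u$, if bounded, has nontangential limits almost everywhere. The corresponding statement for the $p$-Laplacian is false for every $p\ne2$. We also prove that the resulting trace obeys a maximum principle, and that every bounded measurable function with positive essential infimum is a trace. The tools are a two-point inequality, a nonlocal Gauss--Green formula, and the nonlocal superposition principle.
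\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec1}

\noindent
We investigate the boundary values of the solutions of
\begin{equation}\label{dp}
\begin{cases}
\fpl u=f & \text{in $\Omega$}\\
u=0 & \text{in $\Omega^c$}
\end{cases}
\end{equation}
when $u$ is allowed to be unbounded near $\partial\Omega$. Our standing assumptions are that $N\ge2$, $s\in(0,1)$, $p\in(1,\infty)$, $f\in L^\infty(\Omega)$, and that $\Omega\subset\R^N$ is a bounded domain of class $C^{1,1}$. We write $d(x)={\rm dist}(x,\Omega^c)$ and $J(t)=|t|^{p-2}t$. The operator is the fractional $p$-Laplacian, formally given by
\[\fpl u(x)=2\,{\rm P.V.}\int_{\R^N}\frac{J(u(x)-u(y))}{|x-y|^{N+ps}}\,dy.\]
The equation is understood in the local weak sense, so $u$ need not have finite energy up to the boundary.

\smallskip\noindent
Let us first recall the classical picture. By Fatou's theorem, a bounded harmonic function in a smooth domain has nontangential limits at almost every boundary point. For the equation
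\begin{equation}\label{local}
\Delta_pu=0
\end{equation}
this fails as soon as $p\neq2$. Wolff \cite{W} for $p>2$, and Lewis \cite{L} for $p<2$, constructed bounded solutions in the half-plane whose vertical limits exist only on a null set. The case of the disc is treated in \cite{ALV}. What survives is convergence on a set of positive Hausdorff dimension \cite{FGMS,MW}.

\smallskip\noindent
In problem \eqref{dp}, solutions of finite energy are of order $d^s$ at the boundary, and $u/d^s$ is H\"older continuous (see \cite{RS} for $p=2$, \cite{IMS2} for $p>2$, and \cite{IM} for $p<2$). The role of the bounded solutions of \eqref{local} is played by a different family, the so-called large solutions. For $p=2$ they are of order $d^{s-1}$, and the boundary values of $d^{1-s}u$ can be prescribed \cite{A}. The linear Fatou theorem in this setting is proved in \cite{BD} for $C^{1,1}$ domains and in \cite{MR} for Lipschitz domains, by means of the Martin representation.

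\smallskip\noindent
For general $p$, Bianchi, Brasco and Zagati \cite{BBZ} found that there is exactly one negative power $t^{-\gamma}$ which solves the homogeneous equation on the half-line. The exponent $\gamma=\gamma(s,p)\in(0,1/(p-1))$ is the root of
\begin{equation}\label{gamma}
\int_0^1\frac{(t^{-\gamma}-1)^{p-1}\,(1-t^{ps-1+\gamma(p-1)})}{(1-t)^{1+ps}}\,dt=\frac1{ps}.
\end{equation}
It equals $1-s$ for $p=2$, and it tends to $0$ as $s\to1$. Very recently, Del Pezzo and Quaas \cite{DQ} proved, for $C^2$ domains and $f=0$, that solutions which are $o(d^{-\gamma})$ vanish identically, and that for every \emph{continuous} $h>0$ on $\partial\Omega$ there is a unique solution with $d^\gamma u\to h$ uniformly. To our knowledge it has remained open, for every $p\ne2$, whether an arbitrary solution of order $d^{-\gamma}$ has boundary values, and whether discontinuous data are attained.

\smallskip\noindent
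Wolff's example suggests a negative answer. We show that the answer is positive. As usual, $v$ has nontangential limit $\ell$ at $\xi\in\partial\Omega$ if $v(x_j)\to\ell$ whenever $x_j\in\Omega$, $x_j\to\xi$, and $|x_j-\xi|/d(x_j)$ is bounded.

\begin{theorem}\label{main}
Let $s\in(0,1)$, $p>1$, and let $u$ solve \eqref{dp} with $d^\gamma u\in L^\infty(\Omega)$. Then $d^\gamma u$ has a nontangential limit $Tu(\xi)$ at $\mathcal H^{N-1}$-almost every $\xi\in\partial\Omega$.
\end{theorem}

\noindent
Our second result says that the trace $Tu$ controls the solution, and that rough traces do occur. Let $\cS$ be the set of solutions of \eqref{dp} with $f=0$ and $d^\gamma u\in L^\infty(\Omega)$, and let $\cS_+=\{u\in\cS:\inf_\Omega d^\gamma u>0\}$.

\begin{theorem}\label{main2}
Let $s\in(0,1)$ and $p>1$.
\begin{itemize}
\item[(i)] There is $C=C(N,p,s,\Omega)$ such that $\|d^\gamma u\|_{L^\infty(\Omega)}\le C\|Tu\|_{L^\infty(\partial\Omega)}$ for all $u\in\cS$. In particular $u=0$ if $Tu=0$ a.e.
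\item[(ii)] For every $h\in L^\infty(\partial\Omega)$ with ${\rm ess\,inf}\,h>0$ there is $u\in\cS_+$ with $Tu=h$ a.e.
\item[(iii)] If $h$ is moreover continuous, then such $u\in\cS_+$ is unique, and $d^\gamma u\to h$ uniformly at $\partial\Omega$.
\end{itemize}
\end{theorem}

\noindent
Compared with \cite{DQ}, parts (i) and (iii) replace uniform convergence at the boundary by an almost everywhere condition, and (ii) removes the continuity of the datum. We do not prove uniqueness for discontinuous data. Nor do we treat data which vanish or change sign in (ii), or positive solutions with $d^\gamma u$ unbounded in Theorem \ref{main}.

\smallskip\noindent
{\bf Sketch of proof.} Think of a half-space, with $f=0$. The bounded solutions of \eqref{local} oscillate around constants, where the equation degenerates. Large solutions oscillate around multiples of $w=d^{-\gamma}$, whose gradient never vanishes, so here the equation can be linearized. The linearized equation at $w$ has a second solution $\psi=d^\kappa$, with $\kappa=ps-1+\gamma(p-1)>0$. Write $u=vw$. The proof has three steps.
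\begin{enumerate}
\item We test the equations of $u$, $w$, $\psi$ with $\psi g(v)$, $\psi A(v)$, $wB(v)$ respectively, and subtract. Given $g$, we choose $A$ and $B$ so that all terms of order zero and one in $v(x)-v(y)$ cancel. The remainder has a sign if $g$ is a high power of $(v-k_0)_+$ with $k_0\ne0$ (Lemma \ref{twopoint}). This is an algebraic inequality, valid for all $p>1$ and for all pairs of points, however far apart.
\item The resulting identity says that a certain nonlocal flux has a signed divergence. The flux through each level set of $d$ is bounded. Hence the divergence is a finite measure, and the flux has a bounded normal trace $F$ on $\partial\Omega$ (Proposition \ref{gauss}).
\item At almost every $\xi\in\partial\Omega$ this measure has zero density, which forces every blow-up of $\max\{v,k_0\}$ to be constant. The value $F(\xi)$ identifies the constant, so the blow-up is unique.
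\end{enumerate}
The last two steps follow the pattern of the theory of traces for conservation laws, due to Chen and Frid \cite{CF} and Vasseur \cite{V}. For Theorem \ref{main2} we combine the flux identity with barriers, built by means of the superposition principle of Iannizzotto, Mosconi and Squassina \cite{IMS1,IMS2}.

\smallskip\noindent
{\bf Notation.} We put
\[\delta\varphi(x,y)=\varphi(x)-\varphi(y),\qquad d\mu=\frac{dx\,dy}{|x-y|^{N+ps}},\]
\[\kappa=ps-1+\gamma(p-1),\qquad \vartheta=1-\gamma(p-1)=ps-\kappa.\]
For any real $e$, the symbol $t_+^e$ means $t^e$ if $t>0$ and $0$ if $t\le0$. We write $a\vee b=\max\{a,b\}$ and $\R^N_+=\{x_N>0\}$, and we denote by $\chi_E$ the characteristic function of $E$. The letters $c$, $C$ stand for positive constants which may change from line to line.

\section{Preliminaries}\label{sec2}

\noindent
Fix $\rho_0>0$ so small that the nearest point projection onto $\partial\Omega$ is well defined, and $d$ is $C^{1,1}$, in the collar $\Omega_0=\{0<d<\rho_0\}$. By the coarea formula, for every ball $B$ of radius $r$ and every Borel function $\phi\ge0$,
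\begin{equation}\label{coarea}
\int_{B\cap\Omega_0}\phi(d(x))\,dx\le Cr^{N-1}\int_0^{\rho_0}\phi(t)\,dt.
\end{equation}
Since $0<\vartheta<1$, treating $\{d<r\}$ and $\{d\ge r\}$ separately we deduce
\begin{equation}\label{mass}
\int_{B\cap\Omega}d^{\vartheta-1}\,dx\le Cr^{N-1+\vartheta}.
\end{equation}
For an open set $U$, let $X(U)$ be the class of measurable $u:\R^N\to\R$ such that $u\in W^{s,p}_{\rm loc}(U)$ and $|u|^{p-1}(1+|x|)^{-N-ps}\in L^1(\R^N)$. For $u\in X(U)$, the equation $\fpl u=f$ in $U$ means that
\[\iint J(\delta u)\,\delta\varphi\,d\mu=\int f\varphi\,dx\]
for all $\varphi\in W^{s,p}(\R^N)$ with compact support in $U$, or equivalently for all $\varphi\in C_c^\infty(U)$. Inequalities are defined by taking $\varphi\ge0$.

\smallskip\noindent
We collect the known results that we need. The first is \cite[Proposition 2.10]{IMS1} together with \cite[Proposition 2.12]{BLS}.

\begin{proposition}\label{comp}
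{\rm (Comparison and existence)} Let $U\Subset U'$ be open, with $U$ bounded and Lipschitz. If $u_1,u_2\in X(U')$ satisfy $\fpl u_1\le\fpl u_2$ in $U$ and $u_1\le u_2$ in $U^c$, then $u_1\le u_2$. Moreover, for each $u_0\in X(U')$ there is $u\in X(U')$ with $\fpl u=0$ in $U$ and $u=u_0$ in $U^c$.
\end{proposition}

\noindent
The next is \cite[Proposition 2.6]{IMS2}; see also \cite[Lemma 2.8]{IMS1}.

\begin{proposition}\label{spp}
{\rm (Superposition principle)} Let $U\Subset U'$ be bounded open sets, and let $u,\tilde u\in X(U')$ coincide in $U'$. Then in $U$
\[\fpl\tilde u(x)=\fpl u(x)+2\int_{(U')^c}\frac{J(u(x)-\tilde u(y))-J(u(x)-u(y))}{|x-y|^{N+ps}}\,dy.\]
\end{proposition}

\noindent
For a ball $B$ of radius $r$, let $b_B\in W^{s,p}(\R^N)$ solve $\fpl b_B=1$ in $B$, with $b_B=0$ in $B^c$. By \cite[Lemma 2.2]{IMS2}, $b_B$ is comparable to $r^{s/(p-1)}{\rm dist}(\cdot,B^c)^s$.

\smallskip\noindent
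Fix $\sigma$ with $s<\sigma<\min\{1,ps/(p-1)\}$. The following estimate is \cite[Theorem 1.4]{BLS} for $p\ge2$ and \cite[Theorem 1.2]{GL} for $p<2$.

\begin{proposition}\label{int}
{\rm (Interior regularity)} If $\fpl u=f\in L^\infty(U)$ in $U$, then $u\in C^\sigma_{\rm loc}(U)$. Whenever $B_{4r}(x)\Subset U$,
\[r^\sigma[u]_{C^\sigma(B_{r/8}(x))}\le C\|u\|_{L^\infty(B_{2r}(x))}+C\Big(r^{ps}\int_{B_{2r}^c(x)}\frac{|u(y)|^{p-1}}{|x-y|^{N+ps}}\,dy+r^{ps}\|f\|_{L^\infty(U)}\Big)^{\frac1{p-1}}.\]
\end{proposition}

\noindent
Let $u$ solve \eqref{dp} with $|u|\le Md^{-\gamma}$ in $\Omega$, and take $r=d(x)/8$. Then $|u|^{p-1}\le Cd^{\vartheta-1}$. Using \eqref{mass} on dyadic balls, we see that the right-hand side above is at most $Cr^{-\gamma}$. Therefore
\begin{equation}\label{holder}
|u(x)-u(y)|\le Cd(x)^{-\gamma}\min\Big\{1,\frac{|x-y|}{d(x)}\Big\}^\sigma\qquad\text{if }0<d(x)\le d(y),
\end{equation}
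where $C$ depends only on $N,p,s,\Omega,M$ and $\|f\|_\infty$.

\begin{remark}\label{compact}
We shall take limits of two kinds of sequences:
\begin{itemize}
\item[(a)] functions $u_j$ vanishing in $\Omega^c$, with $|u_j|\le Md^{-\gamma}$ in $\Omega$, such that $\fpl u_j=0$ in any given $U\Subset\Omega$ for $j$ large;
\item[(b)] dilations $u_j(x)=r_j^\gamma u(\xi_j+r_jO_jx)$ of a solution $u$ as above, where $\xi_j\in\partial\Omega$, $r_j\to0$, and $O_j$ is a rotation taking $e_N$ to the inner normal at $\xi_j$.
\end{itemize}
The limit domain is $\Omega$ in case (a) and $\R^N_+$ in case (b). The argument leading to \eqref{holder} bounds $u_j$ in $C^\sigma$ on its compact subsets. So a subsequence converges locally uniformly there, and the limit is in $W^{s,p}_{\rm loc}$ because $\sigma>s$. The estimates \eqref{coarea} and \eqref{mass} are invariant under dilations. They show that the functions $|u_j|^{p-1}(1+|x|)^{-N-ps}$ are uniformly integrable and uniformly small in $L^1$ at infinity. Since $\sigma(p-1)+1>ps$, we can pass to the limit in the weak formulation with smooth test functions. Thus the limit solves the homogeneous equation in the limit domain and vanishes outside it.
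\end{remark}

\noindent
We now turn to the one-dimensional profiles. The computation for $t_+^{-\gamma}$ goes back to \cite{BBZ}. We also need the linearized equation.

\begin{lemma}\label{oned}
Equation \eqref{gamma} has a unique root $\gamma\in(0,1/(p-1))$, and $\kappa>0$. Fix $0<\eps<\min\{\gamma,\kappa,\vartheta\}$, put $W_m(t)=t_+^{-\gamma}+m\,t_+^{\eps-\gamma}$, and set
\[\Lambda(e)={\rm P.V.}\int_\R\frac{|1-t_+^{-\gamma}|^{p-2}(1-t_+^e)}{|1-t|^{1+ps}}\,dt,\qquad
\Phi(m)={\rm P.V.}\int_\R\frac{J(W_m(1)-W_m(t))}{|1-t|^{1+ps}}\,dt.\]
Then $\Lambda(-\gamma)=\Lambda(\kappa)=0$. Moreover $\Phi$ is $C^1$ near $0$, with $\Phi(0)=0$ and $\Phi'(0)>0$.
\end{lemma}
\begin{proof}
The left-hand side of \eqref{gamma} is nonpositive when $\kappa\le0$. On the interval of those $\gamma\in(0,1/(p-1))$ for which $\kappa>0$, it is continuous and strictly increasing, with limits $0$ and $+\infty$ at the endpoints. This proves the first claim.

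The half-line $t<0$ contributes $1/(ps)$ to $\Lambda(e)$. On $t>1$ we substitute $t\mapsto1/t$. The resulting mismatch between the truncations at distance $\ell$ from $1$ is $O(\ell^{p-ps})$. For $e\in[-\gamma,\kappa]$ we obtain
\[\Lambda(e)=\frac1{ps}+\int_0^1\frac{(t^{-\gamma}-1)^{p-2}(1-t^e)(1-t^{\kappa-\gamma-e})}{(1-t)^{1+ps}}\,dt.\]
By \eqref{gamma} this vanishes for $e=-\gamma$ and for $e=\kappa$. It is positive for $e=\eps-\gamma$, because $(t^{\eps-\gamma}-1)(1-t^{\kappa-\eps})<(t^{-\gamma}-1)(1-t^\kappa)$ on $(0,1)$.

It remains to differentiate $\Phi$ under the integral sign. Let $|m|$ be small. For $|h|\le1/2$ write $W_m(1)-W_m(1+h)=hq(m,h)$, with $q$ smooth and positive. After pairing $h$ with $-h$, the integrand becomes $(q(m,h)^{p-1}-q(m,-h)^{p-1})h^{p-2-ps}$. This function and its $m$-derivative are $O(h^{p-1-ps})$. For $|t-1|>1/2$, the quantity $|W_m(1)-W_m(t)|$ is comparable to $1+t_+^{-\gamma}$, and its $m$-derivative is $O(1+t_+^{-\gamma})$. Hence $\Phi$ is $C^1$, with $\Phi(0)=\Lambda(-\gamma)=0$ and $\Phi'(0)=(p-1)\Lambda(\eps-\gamma)>0$.
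\end{proof}

\noindent
We shall often use that, for $a,b>0$, $\alpha=a^{-\kappa/\gamma}$ and $\beta=b^{-\kappa/\gamma}$,
\begin{equation}\label{ab}
|\alpha-\beta|\le C(\alpha\vee\beta)\,\frac{|a-b|}{a\vee b}.
\end{equation}
Call $\varrho:\R^N\to\R$ a \emph{defining function} if it is Lipschitz, $\Omega=\{\varrho>0\}$, and $\varrho$ is $C^{1,1}$ with nonzero gradient in a neighborhood of $\partial\Omega$. The signed distance is an example. The next lemma carries the profiles over to $\Omega$ by flattening the boundary, as in \cite[Section 3]{IMS1}.

\begin{lemma}\label{curved}
{\rm (Profiles)} Let $\varrho$ be a defining function, and set $w=\varrho_+^{-\gamma}$, $\psi=\varrho_+^\kappa$, $w_\pm=w\pm\varrho_+^{\eps-\gamma}$. There is $\tau_0>0$ such that the following holds in $U=\{0<\varrho<\tau_0\}$.
\begin{itemize}
\item[(i)] There are functions $R_1,R_2$ with $\psi|R_1|+w|R_2|\le C\varrho^{\vartheta-1}$ such that, for all $\varphi\in C_c^\sigma(U)$,
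\[\iint J(\delta w)\,\delta\varphi\,d\mu=\int R_1\varphi\,dx,\qquad\iint|\delta w|^{p-2}\delta\psi\,\delta\varphi\,d\mu=\int R_2\varphi\,dx.\]
\item[(ii)] $\fpl w_-\le0\le\fpl w_+$.
\end{itemize}
Here $|\delta w|^{p-2}\delta\psi$ is understood to be $0$ where $\delta w=0$.
\end{lemma}
\begin{proof}
Fix $x\in U$ and let $\tau=\varrho(x)$. Let $G(t)$ be any of the functions
\[\tau^\kappa J(\tau^{-\gamma}-t_+^{-\gamma}),\qquad\tau^{-\gamma}|\tau^{-\gamma}-t_+^{-\gamma}|^{p-2}(\tau^\kappa-t_+^\kappa),\qquad\tau^\kappa J(W_{\pm1}(\tau)-W_{\pm1}(t)).\]
Using \eqref{ab} for the second one, we have
\begin{equation}\label{G}
|G(t)|\le C\tau^{\vartheta-1}(\tau+|t|)^\kappa\min\Big\{1,\frac{|t-\tau|}\tau\Big\}^{p-1}+C\tau^\kappa t_+^{\vartheta-1}\chi_{(0,\tau/2)}(t).
\end{equation}
Put $\lambda=|\nabla\varrho(x)|$ and $c_0=\int_{\R^{N-1}}(1+|z'|^2)^{-(N+ps)/2}dz'$. We claim that
\begin{equation}\label{reduce}
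\int_{\{|\varrho(y)-\tau|>\ell\}}\frac{G(\varrho(y))}{|x-y|^{N+ps}}\,dy-c_0\lambda^{ps}\int_{\{|t-\tau|>\ell\}}\frac{G(t)}{|t-\tau|^{1+ps}}\,dt
\end{equation}
is bounded by $C\tau^{\vartheta-1}$ and converges as $\ell\to0$.

Choose coordinates with $\nabla\varrho(x)=\lambda e_N$. The map $y\mapsto z=(y'-x',(\varrho(y)-\tau)/\lambda)$ is $C^{1,1}$, and its differential at $x$ is the identity. It maps a neighborhood of $x$ diffeomorphically onto $\{|z'|<r_1,\,|z_N|<r_1\}$, with $r_1$ independent of $x$, and there
\[|x-y|^{-N-ps}\,dy=|z|^{-N-ps}(1+O(|z|))\,dz.\]
Integration over $|z'|<r_1$ gives $c_0|z_N|^{-1-ps}+O(|z_N|^{-ps})$, and $\varrho(y)=\tau+\lambda z_N$. So the main terms in \eqref{reduce} cancel. What is left is an integral which converges absolutely and is bounded by a multiple of
\[\int_{\{|t-\tau|<\lambda r_1\}}\frac{|G(t)|\,dt}{|t-\tau|^{ps}}+\int_{\{|t-\tau|>\lambda r_1\}}\frac{|G(t)|\,dt}{|t-\tau|^{1+ps}}+\int_{B_{r_1/2}^c(x)}\frac{|G(\varrho(y))|\,dy}{|x-y|^{N+ps}}.\]
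By \eqref{G} and $\kappa+\vartheta=ps$, the first integral is at most $C+C\tau^{\vartheta-1}\int_\tau^Ct^{-\vartheta}dt\le C\tau^{\vartheta-1}$. The other two obey the same bound, since $\kappa<ps$ and $\varrho^{\vartheta-1}\in L^1(\Omega)$. The claim is proved.

By scaling and Lemma \ref{oned}, the one-dimensional integral in \eqref{reduce} converges, locally uniformly in $\tau$. Its limit is $0$ for the first two choices of $G$, and $\tau^{-1}\Phi(\pm\tau^\eps)$ for the third.

The double integrals in (i) converge absolutely, by \eqref{ab} and $p-1+\sigma>ps$. The same is true with $w_\pm$ in place of $w$. So we may restrict them to the symmetric set $\{|\varrho(x)-\varrho(y)|>\ell\}$, use antisymmetry to replace $\delta\varphi$ by $2\varphi(x)$, and let $\ell\to0$. This gives (i), and also
\[\tau^\kappa\fpl w_\pm(x)=2c_0\lambda^{ps}\tau^{-1}\Phi(\pm\tau^\eps)+O(\tau^{\vartheta-1}).\]
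Since $\Phi'(0)>0$ and $\eps<\vartheta$, (ii) follows if $\tau_0$ is small.
\end{proof}

\noindent
In a half-space the difference \eqref{reduce} is zero, so $(x_N)_+^{-\gamma}$ solves the homogeneous equation in $\R^N_+$. In Sections \ref{sec4} and \ref{sec5} we take $\varrho$ to be the signed distance, and we assume $\rho_0\le\tau_0$.

\section{The two-point inequality}\label{sec3}

\noindent
This section contains the algebraic part of the argument. Let $I=[k_0,k_1]$ be a compact interval with $0\notin I$, and let $n\ge2$. For $t\le k_1$ define
\[g(t)=(t-k_0)_+^n,\qquad B(t)=\int_{k_0}^{t\vee k_0}J'(k)g(k)\,dk,\qquad A(t)=J(t)g(t)-B(t).\]
These functions are Lipschitz and vanish for $t\le k_0$, and $B$ is strictly increasing on $I$. Given $a,b>0$ with $a\neq b$, put $\alpha=a^{-\kappa/\gamma}$ and $\beta=b^{-\kappa/\gamma}$. For $t,z\le k_1$ set
\begin{align*}
D(a,t;b,z)&=J(ta-zb)\big(\alpha g(t)-\beta g(z)\big)-J(a-b)\big(\alpha A(t)-\beta A(z)\big)\\
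&\quad-|a-b|^{p-2}(\alpha-\beta)\big(aB(t)-bB(z)\big).
\end{align*}
Later $a,\alpha,t$ will be the values of $w,\psi,u/w$ at $x$, and $b,\beta,z$ their values at $y$.

\begin{lemma}\label{twopoint}
{\rm (Two-point inequality)} There is $n=n(p,s,I)$ such that $D(a,t;b,z)\ge0$, with equality if and only if $t\vee k_0=z\vee k_0$.
\end{lemma}
\begin{proof}
The function $D$ is symmetric in $(a,t)$ and $(b,z)$. It vanishes if $t=z$ or if $t,z\le k_0$. So we assume $t>z\vee k_0$ and prove $D>0$. The constants below depend only on $p,s,I$, and not on $n$.

\smallskip\noindent
{\bf Step 1 (decomposition into levels).} We have
\[g(t)=\int_I\chi_{\{k<t\}}g'(k)\,dk,\qquad A(t)=\int_I\chi_{\{k<t\}}J(k)g'(k)\,dk,\]
\[B(t)=\int_I\chi_{\{k<t\}}(J(t)-J(k))g'(k)\,dk.\]
Insert these formulas in $D$, and put
\[E(t,k)=J(ta-kb)-|a-b|^{p-2}\big(aJ(t)-bJ(k)\big).\]
The coefficient of $g'(k)$ is $(\alpha-\beta)E(t,z)$ for $k<z$. For $z<k<t$ it is
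\[\alpha\big[J(ta-zb)-J(ka-kb)\big]-(\alpha-\beta)|a-b|^{p-2}a\big(J(t)-J(k)\big)=G_1(k)+G_2(k)+(\alpha-\beta)E(t,k),\]
where
\[G_1(k)=\alpha\big[J(ta-zb)-J(ta-kb)\big]\ge0,\qquad G_2(k)=\beta\big[J(ta-kb)-J(ka-kb)\big]\ge0.\]
Thus
\begin{equation}\label{levels}
D=(\alpha-\beta)g(z)E(t,z)+\int_{z\vee k_0}^tg'(k)\big[G_1(k)+G_2(k)+(\alpha-\beta)E(t,k)\big]\,dk.
\end{equation}
If $z<k_0$, then $g(z)=0$ and only $G_1$ depends on $z$, so $D(a,t;b,z)\ge D(a,t;b,k_0)$. Hence we may assume $k_0\le z<t\le k_1$. We introduce
\[\Gamma=(\alpha\vee\beta)(a\vee b),\qquad P(\tau)=\tau(|a-b|+a\tau)^{p-2},\qquad\mathcal I=\int_z^tg'(k)P(t-k)\,dk>0.\]

\smallskip\noindent
{\bf Step 2 (the positive terms).} We claim that
\begin{equation}\label{good}
\int_z^tg'(k)\big(G_1(k)+G_2(k)\big)\,dk\ge c\,\Gamma\mathcal I.
\end{equation}
Let $L=2\max_I|k|/\min_I|k|$. We distinguish two cases.
\begin{itemize}
\item[(a)] Suppose $b\le La$. Then $\beta a\ge c\Gamma$. Apply the standard inequality $J(X+Y)-J(X)\ge c(|X|+Y)^{p-2}Y$, valid for $Y>0$, with $X=k(a-b)$ and $Y=a(t-k)$. Since $|k|$ is comparable to $1$, we get $G_2(k)\ge c\beta aP(t-k)$, and \eqref{good} follows.
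\item[(b)] Suppose $b>La$. Then $\Gamma=\alpha b$, and $|ta-kb|$ is comparable to $b$ for all $k\in I$. Hence $G_1(k)\ge c\alpha b^{p-1}(k-z)$, while $P(t-k)\le Cb^{p-2}(t-k)$. Since $g'$ is nondecreasing,
\[\int_z^tg'(k)(k-z)\,dk\ge\int_z^tg'(k)(t-k)\,dk,\]
and \eqref{good} follows again.
\end{itemize}

\smallskip\noindent
{\bf Step 3 (the error terms).} For $X\ne0$ we have
\begin{equation}\label{taylor}
|X|\,\big|J(X+Y)-J(X)-J'(X)Y\big|\le C(|X|+|Y|)^{p-2}Y^2.
\end{equation}
Indeed, this is Taylor's formula if $|Y|\le|X|/2$, and otherwise each term on the left is at most $C|Y|^p$. For $k\in[z,t)$ put $\tau=t-k$, $X=k(a-b)$ and $Y=a\tau$. Then
\[E(t,k)=\big[J(X+Y)-J(X)-J'(X)Y\big]-a|a-b|^{p-2}\big[J(t)-J(k)-J'(k)\tau\big].\]
We use \eqref{taylor}, the smoothness of $J$ on $I$, and the bound $|a-b|+a\tau\le C(a\vee b)$. They give
\[|a-b|\,|E(t,k)|\le C(|a-b|+a\tau)^{p-2}a^2\tau^2+C|a-b|^{p-1}a\tau^2\le C(a\vee b)^2\tau P(\tau).\]
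By \eqref{ab} we conclude that
\[|\alpha-\beta|\,|E(t,k)|\le C\Gamma Q(t-k),\qquad\text{where }Q(\tau)=\tau P(\tau).\]
Now $Q'\le(p+2)P$, and $g\le(k_1-k_0)g'/n$ on $I$. Integrating by parts,
\[g(z)Q(t-z)+\int_z^tg'(k)Q(t-k)\,dk=\int_z^tg(k)Q'(t-k)\,dk\le\frac Cn\,\mathcal I.\]
Together with \eqref{levels} and \eqref{good}, this yields $D\ge(c-C/n)\Gamma\mathcal I$, which is positive for $n$ large.
\end{proof}

\noindent
From now on $n$ is chosen as in Lemma \ref{twopoint}. We also define
\[\Theta(a,t;b,z)=J(ta-zb)\beta g(z)-J(a-b)\beta A(z)-|a-b|^{p-2}(\alpha-\beta)bB(z).\]
It vanishes if $z\le k_0$, and
\begin{equation}\label{const}
\Theta(a,t;b,t)=B(t)\,|a-b|^{p-2}(a\beta-b\alpha).
\end{equation}
Both $D$ and $\Theta$ are multiplied by $r^{ps-1}$ when $a,b$ are multiplied by $r^{-\gamma}$.

\section{The boundary flux}\label{sec4}

\noindent
Our aim here is to turn Lemma \ref{twopoint} into an identity which involves a bounded function on $\partial\Omega$. Let $u$ solve \eqref{dp}, and suppose that $v=d^\gamma u$ satisfies $|v|\le M$ in $\Omega$. We call $I=[k_0,k_1]$ \emph{admissible} for $u$ if $0\notin I$ and $v\le k_1$ in $\Omega$, and we fix such an interval. Constants may now depend on $N,p,s,\Omega,M,\|f\|_\infty$ and $I$.

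Let $w=d_+^{-\gamma}$, $\psi=d_+^\kappa$, and
\[\Sigma=\{(x,y)\in\Omega\times\Omega:\ d(x)<d(y)\}.\]
On $\Sigma$ we write $D(x,y)$ and $\Theta(x,y)$ for the values of $D$ and $\Theta$ at $(w(x),v(x);w(y),v(y))$.

\begin{lemma}\label{kernel}
For $(x,y)\in\Sigma$ we have $|\Theta(x,y)|\,|x-y|^{-N-ps}\le C\cK(d(x),y-x)$, where
\[\cK(t,h)=\begin{cases}t^{s-1}|h|^{-N-s}&\text{if }|h|\le t\\ t^{\vartheta-1}|h|^{-N-\vartheta}&\text{if }|h|>t.\end{cases}\]
Moreover,
\begin{equation}\label{Kint}
\int_{\R^N}\cK(t,h)\min\Big\{1,\frac{|h|}r\Big\}\,dh\le Ct^{\vartheta-1}r^{-\vartheta}\qquad\text{for }0<t\le2r.
\end{equation}
\end{lemma}
\begin{proof}
Let $t=d(x)$ and $h=y-x$. By \eqref{ab}, $|\delta\psi|\,w(y)\le C\psi(y)|\delta w|$. Using \eqref{holder}, $\sigma>s$, and $d(y)\le t+|h|$, we get
\[|\Theta|\le C\psi(y)\big(|\delta u|+|\delta w|\big)^{p-1}\le C(t+|h|)^\kappa\,t^{\vartheta-1}\min\{1,|h|/t\}^{s(p-1)}.\]
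This is the first claim, because $\kappa+\vartheta=ps$. The second follows by integration in polar coordinates, since $s,\vartheta\in(0,1)$.
\end{proof}

\noindent
Let $\cT$ be the set of nonnegative Lipschitz functions with compact support in $\{x\in\R^N:d(x)<\rho_0\}$. They need not vanish on $\partial\Omega$. For $\zeta\in\cT$ and Borel sets $E\subset\Omega_0$ we define the flux and the dissipation measure
\[\cF(\zeta)=\iint_\Sigma\Theta\,\delta\zeta\,d\mu,\qquad\nu(E)=\iint_{\Sigma\cap\{x\in E\}}D\,d\mu.\]
If $(x,y)\in\Sigma$ and $\delta\zeta\ne0$, then $x\in\Omega_0$. So the first integral converges absolutely, by Lemma \ref{kernel} and \eqref{coarea}. By Lemma \ref{twopoint}, $\nu$ is a nonnegative measure. With $R_1,R_2$ as in Lemma \ref{curved} we also set
\[R=\tfrac12\big(f\psi g(v)-R_1\psi A(v)-R_2wB(v)\big),\qquad\text{so that }|R|\le Cd^{\vartheta-1}\text{ in }\Omega_0.\]

\begin{proposition}\label{gauss}
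{\rm (Gauss--Green formula)} The measure $\nu$ is finite on $\{0<d<\rho_0/2\}$, and there is $F\in L^\infty(\partial\Omega)$ such that
\begin{equation}\label{GG}
\int_{\Omega_0}\zeta\,d\nu+\cF(\zeta)-\int_{\Omega_0}\zeta R\,dx=\int_{\partial\Omega}\zeta F\dS\qquad\text{for all }\zeta\in\cT.
\end{equation}
\end{proposition}
\begin{proof}
{\bf Step 1 (interior identity).} Suppose that $\zeta\in\cT$ has compact support in $\Omega_0$. Then $\zeta\psi g(v)$, $\zeta\psi A(v)$ and $\zeta wB(v)$ belong to $C_c^\sigma(\Omega_0)$. Use the first as a test function in \eqref{dp}, and the other two in the two identities of Lemma \ref{curved} (i). Subtracting, we get
\[\iint\Xi\,d\mu=2\int\zeta R\,dx,\]
where the integral on the left converges absolutely and
\[\Xi=J(\delta u)\,\delta(\zeta\psi g(v))-J(\delta w)\,\delta(\zeta\psi A(v))-|\delta w|^{p-2}\delta\psi\,\delta(\zeta wB(v)).\]
The function $\Xi$ is symmetric, and it vanishes unless $x$ or $y$ lies in $\Omega_0$. If $x\in\Omega$ and $y\notin\Omega$, then
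\[\Xi=\zeta w^{p-1}\psi\,\big(J(v)g(v)-A(v)-B(v)\big)(x)=0.\]
The set of pairs with $x\in\Omega_0$ and $d(x)=d(y)$ is null. Hence $\iint\Xi\,d\mu=2\iint_\Sigma\Xi\,d\mu$. On $\Sigma$, the rule $\delta(\zeta\phi)=\zeta(x)\delta\phi+\phi(y)\delta\zeta$ gives $\Xi=\zeta(x)D+\Theta\,\delta\zeta$. Therefore
\begin{equation}\label{inner}
\int\zeta\,d\nu+\cF(\zeta)=\int\zeta R\,dx.
\end{equation}

\smallskip\noindent
{\bf Step 2 (passage to the boundary).} Let $\zeta\in\cT$ be arbitrary. For $\rho<\rho_0/2$ let $\eta_\rho=\min\{1,(d/\rho-1)_+\}$. Applying \eqref{inner} to $\zeta\eta_\rho$, we find
\begin{equation}\label{cut}
\int\zeta\eta_\rho\,d\nu+\iint_\Sigma\eta_\rho(y)\,\Theta\,\delta\zeta\,d\mu-\int\zeta\eta_\rho R\,dx=\int_\Omega\zeta F_\rho\,dx,
\end{equation}
where
\[F_\rho(x)=\int_{\{d(y)>d(x)\}}\Theta(x,y)\,\frac{\eta_\rho(y)-\eta_\rho(x)}{|x-y|^{N+ps}}\,dy.\]
The function $F_\rho$ vanishes where $d\ge2\rho$, and $|F_\rho|\le Cd^{\vartheta-1}\rho^{-\vartheta}$ by Lemma \ref{kernel}. By \eqref{coarea}, for every ball $B$ of radius $r$,
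\[\int_{B\cap\Omega}|F_\rho|\,dx\le Cr^{N-1}.\]
So, along a sequence $\rho\to0$ which does not depend on $\zeta$, the measures $F_\rho\,dx$ converge weakly. The limit is supported on $\partial\Omega$, and its total variation on balls of radius $r$ is at most $Cr^{N-1}$. It therefore has a density $F\in L^\infty(\partial\Omega)$ with respect to $\mathcal H^{N-1}$.

We now let $\rho\to0$ in \eqref{cut}, using monotone convergence in the first term and dominated convergence in the next two. This gives \eqref{GG}, with $\int\zeta\,d\nu<\infty$. Choosing $\zeta=1$ on $\{0<d<\rho_0/2\}$ proves the first assertion.
\end{proof}

\noindent
We next compute the flux along blow-ups. Let $\xi_j$, $r_j$, $O_j$ be as in Remark \ref{compact} (b), and set
\begin{equation}\label{blow}
S_j(x)=\xi_j+r_jO_jx,\qquad v_j=v\circ S_j,\qquad d_j=\frac{d\circ S_j}{r_j},\qquad\zeta_j=\zeta_0\circ S_j^{-1},
\end{equation}
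where $\zeta_0(x)=(1-|x|)_+$. Then $d_j\to(x_N)_+$ locally uniformly in $\R^N$. Up to a subsequence, $v_j$ converges locally uniformly in $\R^N_+$ to a continuous function $V$. By \eqref{mass},
\begin{equation}\label{Rsmall}
r_j^{1-N}\int_{\Omega_0}\zeta_j|R|\,dx\le Cr_j^\vartheta\to0.
\end{equation}

\begin{lemma}\label{flux}
There is $c_1=c_1(N,p,s)>0$ with the following property. If $V\vee k_0$ is equal to a constant $k$, then $r_j^{1-N}\cF(\zeta_j)\to c_1B(k)$.
\end{lemma}
\begin{proof}
By homogeneity, and writing $y=x+h$,
\[r_j^{1-N}\cF(\zeta_j)=\iint_{\{0<d_j(x)<d_j(y)\}}\Theta\big(d_j(x)^{-\gamma},v_j(x);d_j(y)^{-\gamma},v_j(y)\big)\,\frac{\zeta_0(x)-\zeta_0(y)}{|h|^{N+ps}}\,dx\,dh.\]
Where the integrand is nonzero, we have $x\in B_1(0)\cup B_1(-h)$ and $d_j(x)<1$. Let $E\subset(0,1)\times\R^N$ be a Borel set. By Lemma \ref{kernel} and \eqref{coarea}, the integral of the absolute value over $\{(d_j(x),h)\in E\}$ is at most
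\[C\iint_E\cK(t,h)\min\{1,|h|\}\,dt\,dh,\]
and this integrand is summable on $(0,1)\times\R^N$ by \eqref{Kint}. So, up to an error which tends to $0$ with $\lambda$ uniformly in $j$, we may restrict to the set where $d_j(x)>\lambda$ and $\lambda<|h|<1/\lambda$. There the integrands are uniformly bounded, are supported in a fixed bounded set, and converge a.e.

Either $V\le k_0$, in which case the limit is $0=B(k_0)$, or $V\equiv k>k_0$. In the second case \eqref{const} shows that the limit is $c_1B(k)$, with
\[c_1=\iint_{\{0<x_N<y_N\}}\Theta_0(x_N,y_N)\,\delta\zeta_0\,d\mu,\qquad\Theta_0(t,t')=(t^{-\gamma}-t'^{-\gamma})^{p-2}(t^{-\gamma}t'^\kappa-t'^{-\gamma}t^\kappa).\]
Note that $\Theta_0(t,t')>0$ for $t<t'$. Let $Z(t)=\int_{\R^{N-1}}\zeta_0(x',t)\,dx'$. Integrating first in $x'$ and then in $h'$, we get
\[c_1=c_0\iint_{\{0<t<t'\}}\Theta_0(t,t')\,\frac{Z(t)-Z(t')}{(t'-t)^{1+ps}}\,dt\,dt'.\]
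This is positive, since $Z$ is nonincreasing and nonconstant on $(0,\infty)$.
\end{proof}

\section{Nontangential limits}\label{sec5}

\noindent
We keep the setting of Section \ref{sec4} and put $c_*=c_1/Z(0)$. The following proposition identifies $F$.

\begin{proposition}\label{limit}
For a.e.\ $\xi\in\partial\Omega$, the function $B(v)$ has nontangential limit $F(\xi)/c_*$ at $\xi$.
\end{proposition}
\begin{proof}
Near $\partial\Omega$ the measure $\nu$ is finite, and it is singular with respect to the surface measure of $\partial\Omega$. By the differentiation theorem for measures, a.e.\ $\xi\in\partial\Omega$ is a Lebesgue point of $F$ and satisfies
\begin{equation}\label{density}
\nu(B_r(\xi)\cap\Omega_0)=o(r^{N-1})\qquad\text{as }r\to0.
\end{equation}
Fix such a $\xi$, and let $x_j\to\xi$ nontangentially. It is enough to show that $B(v(x_j))\to F(\xi)/c_*$ along a subsequence. Use \eqref{blow} with $\xi_j=\xi$ and $r_j=|x_j-\xi|$, and pass to a subsequence with $v_j\to V$. For every $L>0$, homogeneity and \eqref{density} give
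\[\iint_{\{|x|<L,\ 0<d_j(x)<d_j(y)\}}D\big(d_j(x)^{-\gamma},v_j(x);d_j(y)^{-\gamma},v_j(y)\big)\,d\mu=\frac{\nu(B_{Lr_j}(\xi)\cap\Omega_0)}{r_j^{N-1}}\to0.\]
Since $D\ge0$, Fatou's lemma yields $D(x_N^{-\gamma},V(x);y_N^{-\gamma},V(y))=0$ for a.e.\ pair with $0<x_N<y_N$. By the equality case in Lemma \ref{twopoint} and the continuity of $V$, the function $V\vee k_0$ is a constant $k$.

Now take $\zeta=\zeta_j$ in \eqref{GG} and divide by $r_j^{N-1}$. The first and third terms tend to $0$, by \eqref{density} and \eqref{Rsmall}. The second tends to $c_1B(k)$ by Lemma \ref{flux}. The right-hand side tends to $Z(0)F(\xi)$, because $\xi$ is a Lebesgue point. Hence $B(V)\equiv B(k)=F(\xi)/c_*$.

The points $S_j^{-1}(x_j)$ stay in a compact subset of $\R^N_+$, so $B(v(x_j))\to F(\xi)/c_*$.
\end{proof}

\noindent
{\em Proof of Theorem \ref{main}.} Let $|v|\le M$ with $M>1$. For each integer $i\ge1$, the interval $[1/i,M]$ is admissible for $u$. It is also admissible for $-u$, which solves \eqref{dp} with $-f$. The corresponding function $B$ is continuous, vanishes below $1/i$, and is strictly increasing on $[1/i,M]$. By Proposition \ref{limit}, outside a null subset of $\partial\Omega$, all the functions $v\vee(1/i)$ and $(-v)\vee(1/i)$ have nontangential limits. Their differences $v\vee(1/i)-(-v)\vee(1/i)$ converge to $v$ uniformly in $\Omega$ as $i\to\infty$. Hence $v$ has a nontangential limit outside the same null set. \qed

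\smallskip\noindent
Going back to \eqref{GG}, we have proved that for every admissible interval and every $\zeta\in\cT$
\begin{equation}\label{trace}
c_*\int_{\partial\Omega}\zeta B(Tu)\dS=\int_{\Omega_0}\zeta\,d\nu+\cF(\zeta)-\int_{\Omega_0}\zeta R\,dx.
\end{equation}

\section{The Dirichlet problem}\label{sec6}

\noindent
In this last section $f=0$, and we prove Theorem \ref{main2}. We begin with a strong comparison principle for the half-space profile.

\begin{lemma}\label{touch}
Let $k\ne0$ and $\phi=k(x_N)_+^{-\gamma}$. Suppose that $\fpl U=0$ in $\R^N_+$, that $U\le\phi$ in $\R^N$, and that $U(e_N)=\phi(e_N)$. Then $U=\phi$ in $\R^N_+$.
\end{lemma}
\begin{proof}
By \cite[Theorem 1.2]{KKL}, continuous weak solutions are viscosity solutions. In particular, let a $C^2$ function touch a solution from above in $B_r(x_0)$ at $x_0$, with nonzero gradient at $x_0$. If we replace the solution by this function in $B_r(x_0)$, the principal value integral defining $\fpl$ at $x_0$ is nonpositive. The opposite inequality holds for touching from below.

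Applied to the solution $\phi$ itself, this shows that its principal value integral at $e_N$ is zero. Applying it to $U$ and subtracting, we obtain for all small $r$
\[\int_{B_r^c(e_N)}\frac{J(k-U(y))-J(k-\phi(y))}{|e_N-y|^{N+ps}}\,dy\le0.\]
The integrand is nonnegative, so $U=\phi$ a.e.\ outside $B_r(e_N)$. Let $r\to0$.
\end{proof}

\noindent
The next result converts almost everywhere information on the trace into a uniform bound.

\begin{proposition}\label{maxp}
{\rm (Maximum principle)} Let $u\in\cS$, $v=d^\gamma u$, and $H\in C(\overline\Omega)$. Assume that either $H>0$ or $\sup_\Omega v<0$. If $Tu\le H$ a.e.\ on $\partial\Omega$, then
\[\limsup_{x\in\Omega,\ d(x)\to0}\big(v(x)-H(x)\big)\le0.\]
\end{proposition}
\begin{proof}
Suppose that the upper limit is $\ell>0$, and that it is attained along $x_j\to\xi\in\partial\Omega$. Put $k=H(\xi)+\ell$ and $k_1=\sup_\Omega v\ge k$. Choose $k_0\in(H(\xi),k)$. Under either assumption $0\notin[k_0,k_1]$, so this interval is admissible and $k\neq0$.

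Use \eqref{blow} with $r_j=d(x_j)$ and with $\xi_j$ the projection of $x_j$ on $\partial\Omega$, so that $S_j(e_N)=x_j$. The limit $V$ satisfies $V\le k$ and $V(e_N)=k$. By Remark \ref{compact}, $V\,(x_N)_+^{-\gamma}$ solves the homogeneous equation in $\R^N_+$. Lemma \ref{touch} gives $V\equiv k$, and then Lemma \ref{flux} gives
\[r_j^{1-N}\cF(\zeta_j)\to c_1B(k)>0.\]
On the other hand, for $j$ large we have $Tu\le H<k_0$, and hence $B(Tu)=0$, a.e.\ on $\partial\Omega\cap{\rm supp}\,\zeta_j$. By \eqref{trace}, $\nu\ge0$ and \eqref{Rsmall}, we get $\limsup r_j^{1-N}\cF(\zeta_j)\le0$. This is a contradiction.
\end{proof}

\noindent
We shall combine this with the following consequence of Proposition \ref{comp}, applied in $\{d>\rho\}$ for small $\rho$:
\begin{equation}\label{near}
u_1,u_2\in\cS,\quad u_1\le u_2\text{ near }\partial\Omega\quad\Longrightarrow\quad u_1\le u_2\text{ in }\Omega.
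\end{equation}
We also need solutions with smooth positive data. In $C^2$ domains their existence is a special case of the theorem of \cite{DQ}. We give a proof for $C^{1,1}$ domains.

\begin{lemma}\label{smooth}
Let $H\in C^2(\R^N)$ be positive, and constant outside a compact set. Then there is $u_H\in\cS_+$ such that $d^\gamma u_H-H\to0$ uniformly at $\partial\Omega$.
\end{lemma}
\begin{proof}
Let $\varrho$ be the product of $H^{-1/\gamma}$ and the signed distance. This is a defining function. Let $w,w_\pm,\tau_0$ be as in Lemma \ref{curved}, so that $w=Hd^{-\gamma}$ in $\Omega$. Fix $\tau_1<\tau_0$ so small that the level sets $\{\varrho=t\}$, $0<t\le\tau_1$, are $C^{1,1}$ hypersurfaces. For $j$ large, let $u_j$ solve
\[\begin{cases}
\fpl u_j=0&\text{in }\{\varrho>1/j\}\\
u_j=w&\text{in }\{\varrho\le1/j\}.
\end{cases}\]
By comparison $u_j\ge0$. Let $M_j$ be the maximum of $u_j$ on $\{\varrho\ge\tau_1\}$, and let $M_0$ be the maximum of $|w_-|$ there. By Lemma \ref{curved} (ii) and Proposition \ref{spp}, in $\{1/j<\varrho<\tau_1\}$ the function $w_++M_j\chi_\Omega$ is a supersolution and $w_--M_0\chi_\Omega$ is a subsolution. Proposition \ref{comp} gives
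\begin{equation}\label{trap}
w_--M_0\le u_j\le w_++M_j\qquad\text{in }\Omega.
\end{equation}

We claim that $M_j$ is bounded. Let $M_j=u_j(x_j)$ with $\varrho(x_j)\ge\tau_1$. Choose $r>0$, independent of $j$, such that $B_{2r}(x_j)\subset\{\varrho>\tau_1/2\}$. Put $B=B_r(x_j)$, $E=\{0<\varrho<\tau_1/2\}$, and $K=M_j+\max_{\{\varrho\ge\tau_1/2\}}w_+$. For small $\theta>0$ consider
\[\phi=K\chi_\Omega-\theta Kb_B+w_+\chi_E.\]
By \eqref{trap}, $\phi\ge u_j$ in $B^c$. We compare $\phi$ with $K-\theta Kb_B$ by means of Proposition \ref{spp}. For $x\in B$ this gives
\begin{align*}
\fpl\phi(x)&=-(\theta K)^{p-1}+2\int_{\Omega^c}\frac{J(K-\theta Kb_B(x))+J(\theta Kb_B(x))}{|x-y|^{N+ps}}\,dy\\
&\quad-2\int_E\frac{J(w_+(y)+\theta Kb_B(x))-J(\theta Kb_B(x))}{|x-y|^{N+ps}}\,dy\\
&\ge(c-C\theta^{p-1})K^{p-1}-C,
\end{align*}
because $w_+^{p-1}\in L^1(\Omega)$. The constants do not depend on $j$. Fix $\theta$ with $C\theta^{p-1}\le c/2$. Then either $K$ is bounded by a constant independent of $j$, or $\phi$ is a supersolution in $B$. In the latter case $u_j\le\phi$, so that
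\[M_j\le(1-c\theta)K\le(1-c\theta)(M_j+C).\]
The claim follows.

By \eqref{trap} and Remark \ref{compact}, a subsequence converges to some $u\in\cS$ with $u\ge0$ and $w_--C\le u\le w_++C$ in $\Omega$. Thus $d^\gamma u-H\to0$ uniformly at $\partial\Omega$.

It remains to check that $u>0$ in $\Omega$. Given a ball $B\Subset\Omega$, choose a boundary strip $E'\subset\Omega$, at positive distance from $B$, in which $u\ge1$. By Proposition \ref{spp}, for small $\theta$ we have $\fpl(\theta b_B+\chi_{E'})\le\theta^{p-1}-c\le0$ in $B$. By comparison $u\ge\theta b_B>0$ in $B$. Hence $u\in\cS_+$.
\end{proof}

\noindent
{\em Proof of Theorem \ref{main2}.} Let $u_*$ be the solution given by Lemma \ref{smooth} for $H\equiv1$.

\smallskip\noindent
(i) Let $\lambda>\lambda'>\|Tu\|_\infty$. Proposition \ref{maxp}, applied to $\pm u$ with $H\equiv\lambda'$, gives $|u|\le\lambda u_*$ near $\partial\Omega$. By \eqref{near} this holds in all of $\Omega$. Hence $|u|\le\|Tu\|_\infty u_*\le C\|Tu\|_\infty d^{-\gamma}$.

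\smallskip\noindent
(ii) Let $0<m\le h\le M$ a.e. Choose functions $H_j$ as in Lemma \ref{smooth}, with $m\le H_j\le M$ and $H_j\to h$ a.e.\ on $\partial\Omega$. Put $u_j=u_{H_j}$. By \eqref{near}, $mu_*/2\le u_j\le2Mu_*$. So there are $0<k_0<k_1$ such that
\[k_0\le d^\gamma u_j\le k_1\qquad\text{in }\Omega,\text{ for all }j.\]
By Remark \ref{compact}, a subsequence converges locally uniformly to some $u\in\cS_+$, which satisfies the same bounds. Write \eqref{trace} for $u_j$ with the interval $[k_0,k_1]$:
\[c_*\int_{\partial\Omega}\zeta B(H_j)\dS=\int_{\Omega_0}\zeta\,d\nu_j+\cF_j(\zeta)-\int_{\Omega_0}\zeta R^{(j)}\,dx,\]
where $\nu_j$, $\cF_j$, $R^{(j)}$ are the objects of Section \ref{sec4} associated with $u_j$. The bounds in Lemma \ref{kernel} and on $R^{(j)}$ are uniform in $j$. So the last two terms converge to the corresponding terms for $u$, by dominated convergence. Since $D\ge0$, Fatou's lemma gives $\liminf\int\zeta\,d\nu_j\ge\int\zeta\,d\nu$. Comparing with \eqref{trace} for $u$, we obtain
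\[\int_{\partial\Omega}\zeta B(h)\dS\ge\int_{\partial\Omega}\zeta B(Tu)\dS\qquad\text{for all }\zeta\in\cT.\]
Both $h$ and $Tu$ take values in $[k_0,k_1]$, where $B$ is strictly increasing. Hence $Tu\le h$ a.e. The interval $[-k_1,-k_0]$ is admissible for $-u_j$ and $-u$, and the same argument gives $-Tu\le-h$ a.e. Thus $Tu=h$ a.e.

\smallskip\noindent
(iii) Extend $h$ to a positive function $H\in C(\overline\Omega)$, and let $u\in\cS_+$ satisfy $Tu=h$ a.e. Proposition \ref{maxp} applies to both pairs $(u,H)$ and $(-u,-H)$. It shows that $d^\gamma u-H\to0$ uniformly at $\partial\Omega$. If $\tilde u\in\cS_+$ has the same trace, then for every $\lambda>1$ we have $u\le\lambda\tilde u$ near $\partial\Omega$, and hence in $\Omega$ by \eqref{near}. Letting $\lambda\to1$ and exchanging the roles of $u$ and $\tilde u$, we conclude that $u=\tilde u$. \qed

\end{document}
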